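# Decremental Approximate Distance Oracles in Planar Digraphs

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a decremental $(1+\varepsilon)$-approximate all-pairs distance oracle for directed planar graphs. For $n$ vertices and integer weights up to $W$, it handles arc deletions and weight increases in $n\cdot 2^{O(\sqrt{\log n\log\log n})}(\log(nW)/\varepsilon)^{O(1)}$ expected total time. A query takes $(\log(nW)/\varepsilon)^{O(1)}$ worst-case time. For constant $\varepsilon$ and polynomial weights, the total update time is thus almost linear and the query time is polylogarithmic. The best previous oracle needs $\widetilde O(n^{3/2})$ total time and $\widetilde O(\sqrt n)$ time per query. Our data structure is Monte Carlo and assumes an oblivious adversary.

## 1 Introduction

A dynamic graph data structure answers questions about a graph that keeps changing. It is *decremental* if the only changes are deletions and weight increases. Ideally, a whole sequence of such changes should cost little more than reading the graph, and each query should take polylogarithmic time.

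This paper studies *decremental approximate distance oracles* in digraphs: a query names two vertices and asks for their current distance up to a factor $1+\varepsilon$. In the bounds quoted below, $\varepsilon$ is constant and the weights are polynomial. For general digraphs, Bernstein [3] achieved $\widetilde O(mn)$ total time with constant query time. Very recently, Cui, Li, Miao and Wang [6] obtained $m^{1+o(1)}$ total time for distances from one fixed source. For all pairs, both approaches take quadratic time even on sparse graphs.

Planar graphs allow much more. Thorup's static oracle for planar digraphs [17] has near-linear construction time and almost constant query time. For *undirected* planar graphs, Abraham, Chechik and Gavoille [2] gave a fully dynamic approximate oracle with $\widetilde O(\sqrt n)$ time per operation. Filtser, Goranci, Patel and Probst Gutenberg [10] reduced this to $n^{o(1)}$. They rely on planar emulators of near-linear size, which do not exist for digraphs, even for reachability [13].

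For *directed* planar graphs, the known dynamic distance oracles all take polynomial time per update or per query. Exact distances can be maintained in $\widetilde O(n^{2/3})$ time per operation [9, 15], or in $\widetilde O(\sqrt n)$ time under weight decreases or offline [7]; see [1] for conditional lower bounds. In the decremental setting, Karczmarz [12] gave a $(1+\varepsilon)$-approximate oracle with $\widetilde O(n^{3/2})$ total time and $\widetilde O(\sqrt n)$ query time. For reachability alone, he also obtained $\widetilde O(n^2/t)$ total time with $\widetilde O(\sqrt t)$ query time, for any $t\in[1,n]$.

We remove the polynomial overhead from updates and queries at once. Our oracle (Theorem 5.6) has $n^{1+o(1)}$ total update time and polylogarithmic query time, and so is optimal up to subpolynomial factors.

**Overview.** We follow the scheme that Italiano, Karczmarz, Łącki and Sankowski [11] devised for decremental single-source reachability. For each piece of a recursive decomposition, they maintain reachability between the boundary vertices, both in the piece and in its complement. These matrices have total size $O(n\log n)$ and change monotonically. Their rows consist of a few intervals of "active" columns, so each changed entry is cheap to process.

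Rounded distances also change rarely. However, we need a replacement for the interval structure, and a way to answer a query without visiting the $\Theta(\sqrt n)$ vertices of a separator. Section 3 supplies two structural results for this purpose.

* The vertices on a face admit a single *reference vector*, which changes monotonically. At a given scale, the distances from any vertex to the face equal this vector plus a function of variation $O(\log^2 n)$. They therefore have an approximate description of polylogarithmic size.
* When perturbed distances are propagated from the boundary of a disc to the boundary of a larger disc, the variation of the perturbation does not increase. Short descriptions therefore stay short as a query climbs the decomposition. This is a min-plus relative of the variation-diminishing property of totally positive matrices [14].

Section 4 uses the first result to merge decremental distance matrices in time nearly proportional to their size. Section 5 builds the oracle, and Section 6 applies it to shortest cycles.

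Several other ingredients are borrowed. Boundary distance matrices and their Monge property were exploited by Fakcharoenphol and Rao [9]. Section 4 adapts Even–Shiloach trees [8] and Bernstein's hierarchy of sampled sources [3]. Its random witnesses follow the familiar principle that a random representative outlives half of its set, as in [16]. Section 5.2 uses Cohen's separator shortcuts [4] and her estimation of sums by exponential variables [5].

## 2 Preliminaries

**Decompositions.** Let $H$ be a subgraph of a plane graph $G$. We write $G-H$ for the subgraph formed by the edges outside $H$, and set $\partial H=V(H)\cap V(G-H)$. A face of $H$ that is not a face of $G$ is a *hole*.

A *simple recursive decomposition* is a binary tree of $O(n)$ connected subgraphs, called *pieces*, with these properties:

* The root is $G$, the height is $O(\log n)$, and leaves have $O(1)$ edges.
* The children of a piece partition its edges.
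* Each piece has $O(1)$ holes, bounded by vertex-disjoint simple cycles.
* $\sum_H|\partial H|^2=O(n\log n)$.

Our $\partial H$ agrees with the inductive definition in [11], by Lemma 6.4 there.

**Lemma 2.1** ([11, Lemma 6.1 and Section 8]). *Given a planar digraph of size $O(n)$, one can compute in $O(n\log n)$ time a loopless plane digraph $G'$ of size $O(n)$ with a simple recursive decomposition. The vertices of $G'$ are partitioned into groups, one per input vertex. A set $E_0$ of arcs inside the groups makes each group strongly connected. Each input arc $uv$ has its own copy outside $E_0$, leading from the group of $u$ to the group of $v$.*

**The input.** We are given a planar digraph with $n$ vertices and $O(n)$ arcs, whose weights remain integers in $[1,W]$. The updates do not depend on our random bits. We may assume $\varepsilon\ge 1/n$ and $\log W\le n$, since otherwise Dijkstra's algorithm meets the query bound.

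Apply Lemma 2.1 and let $s=\lceil |V(G')|/\varepsilon\rceil$. Arcs of $E_0$ get weight $1$. The copy of an arc of weight $\omega$ gets weight $s\omega$, rounded up to a power of $1+\varepsilon$. All other arcs, including copies of deleted arcs, get weight $20snW$. We also add the reverse of every arc, with weight $20snW$.

A finite distance $d$ between distinct input vertices becomes a distance in $[sd,(1+2\varepsilon)sd]$ between any members of their groups. An infinite distance becomes at least $20snW$, and can be recognized from an approximation. Only $n^{O(1)}$ updates change a rounded weight, and we discard the others.

After rescaling $\varepsilon$ and renaming $n$ and $W$, we have a connected plane graph $G$ with a simple recursive decomposition. Each edge carries two opposite arcs with nondecreasing weights in $[1,W]$. Let $d_K$ denote distance in a subgraph $K$, and let $L=\log(nW)$. Every construction below also applies to the reversed graph.

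**Discs and rims.** For a hole $h$ of a piece $H$, let $G_h$ be formed by the edges inside $h$. The graphs $G_h$ are vertex-disjoint and their union is $G-H$. We call $D=G-G_h$ a *disc* of $H$. It is connected and has $h$ as a face.

A *rim* of $K$ is a sequence $x_0,\dots,x_{k-1}$ of distinct vertices such that, for $a<b<c<d$, every $x_a$–$x_c$ path in $K$ meets every $x_b$–$x_d$ path in $K$. By the Jordan curve theorem, the set $V(D)\cap V(G_h)\subseteq\partial H$, ordered around $h$, is a rim of each of $H$, $D$, $G_h$ and $G-H$. We call it *the rim of $D$*. The rims of the discs of $H$ partition $\partial H$.

A *block of level $j$* consists of the rim vertices with indices in some range $[a2^j,(a+1)2^j)$. Every interval splits into $O(\log n)$ blocks. For a subset $B$ of a rim, $\operatorname{rk}(B)$ is the least level of a block containing $B$.

The *variation* $\operatorname{var}\varphi$ of a function on a cyclic sequence is the sum of the absolute differences of cyclically consecutive values. It is subadditive, and it does not grow when we pass to a subsequence or apply a 1-Lipschitz map. If all sublevel sets are cyclic intervals, then $\operatorname{var}\varphi=2(\max\varphi-\min\varphi)$.

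**Estimates and scales.** An *$\eta$-estimate* of a nondecreasing quantity $d$ is a stored nondecreasing value in $[d,(1+\eta)d]$ that changes $O(L/\eta)$ times. Our quantities lie in $\{0,\infty\}\cup[1,(nW)^{O(1)}]$. So any nondecreasing value in $[d,(1+\eta/3)d]$ becomes an $\eta$-estimate when rounded up to a power of $1+\eta/3$. Rounding leaves $0$ and $\infty$ unchanged.

A *scale* is a power of two $\Delta\in[1,8nW]$. Working *at scale $\Delta$* means dividing all lengths by $\Delta$. We write $[t]=\min(t,1)$, $t^+=\max(t,0)$ and $t^-=\max(-t,0)$.

Real arithmetic, rounding, logarithms, exponentials and random sampling have unit cost. "With high probability" means with probability $1-n^{-c}$ for any desired constant $c$. Each component receives inputs independent of its own random bits, and we analyze it assuming that those inputs are correct. All components take polynomial time even after a failure, so failures do not affect the expected time. A query is cut off if it exceeds its time bound.

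## 3 Structural Properties of Distances in Plane Digraphs

Fix a scale. We begin with a standard observation.

**Lemma 3.1.** *In a digraph with nonnegative weights, let $u,v$ be vertices and let $\theta\in\mathbb R$. Among the vertices reachable from $u$ or $v$, those $z$ with $d(v,z)-d(u,z)\le\theta$ form a set that is either empty, or weakly connected and contains $v$. The remaining ones form a set that is either empty, or weakly connected and contains $u$.*

*Proof.* By the triangle inequality, if $z$ is in the first set, then so is every vertex of a shortest $v\to z$ path. The same holds for the second set and a shortest $u\to z$ path. ∎

The two sets cannot alternate on a rim. Hence the sublevel sets of $d(v,\cdot)-d(u,\cdot)$ on a rim are cyclic intervals.

### 3.1 The Reference Vector

Let $S$ be a rim of $K$, let $S\subseteq Y\subseteq V(K)$, and write $d=d_K$. Let $B_r(u)=\{x\in S:d(u,x)\le r\}$. An integer function $\rho$ on $Y$ is a *ranking* if
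$$\operatorname{rk}(B_1(u))\le\rho(u)\le\operatorname{rk}(B_2(u))\qquad\text{for all }u\in Y.$$
For a ranking $\rho$ and $x\in S$, define
$$c(x)=\sum_{u\in Y}n^{\rho(u)}e^{-d(u,x)},\qquad w^*(x)=-\ln c(x).\tag{1}$$
Put $R=\lceil(1+\lceil\log_2n\rceil)\ln n\rceil$. Then $\sum_u n^{\rho(u)}\le e^R$, and the term $u=x$ gives $c(x)\ge1$. Thus $-R\le w^*\le0$.

**Lemma 3.2.** *There is a bound $T=O(R)$ such that, for every $v\in Y$, some $\varphi:S\to[0,R+1]$ satisfies*
$$[w^*+\varphi]=[d(v,\cdot)]\qquad\text{and}\qquad\operatorname{var}\varphi\le T.$$

*Proof.* Let $B=B_1(v)$, and let $f(x)=d(v,x)+\ln c(x)\in[0,R+1]$ for $x\in B$. We need $\varphi=f$ on $B$ and $\varphi\ge1+\ln c$ outside $B$. If $|B|\le1$, take $\varphi=R+1$ outside $B$.

Otherwise $r=\operatorname{rk}(B)\ge1$, and $B$ lies in the union of two blocks of level $r-1$. Fix one of them, $J$, and an integer $i\in\{0,\dots,R\}$. Let $I=I_{i,J}$ be the smallest interval containing all $x\in B\cap J$ with $f(x)\le i+1$. Suppose it is nonempty, with ends $x$ and $x'$. Then $c(x),c(x')\le e^{i+1}$. Define
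$$m_u=n^{\rho(u)}\max_{y\in I}e^{-d(u,y)}.$$
We claim that
$$\sum_{u\in Y}m_u\le(e+e^3)\bigl(c(x)+c(x')\bigr)=O(e^i).\tag{2}$$

The vertices with $\rho(u)<r$ contribute at most $n\cdot n^{r-1}\le n^{\rho(v)}\le e\,c(x)$ in total.

Now let $\rho(u)\ge r$ and $m_u>0$, and let $y\in I$ attain the maximum. Since $\operatorname{rk}(B_2(u))\ge r$, some $o\in S\setminus J$ has $d(u,o)\le2$. If $y\notin\{x,x'\}$, the pair $\{x,x'\}$ separates $y$ from $o$ on the rim. So one of the shortest paths $u\to y$, $u\to o$ meets one of the shortest paths $v\to x$, $v\to x'$. The latter have length at most $1$, whence
$$\min\{d(u,x),d(u,x')\}\le d(u,y)+3.$$
This also holds if $y\in\{x,x'\}$. Therefore $m_u\le e^3n^{\rho(u)}(e^{-d(u,x)}+e^{-d(u,x')})$, and summing gives (2).

For each $y\in S$ reachable from $u$ or $v$, put
$$t_u(y)=\min\{e\,m_u,\ n^{\rho(u)}e^{d(v,y)-d(u,y)}\}.$$
At the other rim vertices, copy the nearest preceding value. By Lemma 3.1, $\operatorname{var}t_u\le2e\,m_u$. So $t=\sum_ut_u$ has variation $O(e^i)$. For $y\in I\cap B$, each minimum is attained by its second term, and $t(y)=e^{f(y)}$. For $y\in I\setminus B$, we have $t_u(y)\ge e\,n^{\rho(u)}e^{-d(u,y)}$, and hence $t(y)\ge e\,c(y)$.

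On each of the two intervals $I_{i,J}$, define $\chi_i=[(\ln t-i)^+]$, using that interval's function $t$. Set $\chi_i=1$ elsewhere. The map $t\mapsto[(\ln t-i)^+]$ is $e^{-i}$-Lipschitz, so $\operatorname{var}\chi_i=O(1)$. Moreover,
$$\chi_i=[(f-i)^+]\ \text{ on }B,\qquad\chi_i\ge[(1+\ln c-i)^+]\ \text{ outside }B.$$
Here we used that $f>i+1$ at the vertices of $B$ outside both intervals. Since $\sum_{i=0}^R[(s-i)^+]=s$ for $s\in[0,R+1]$, the function $\varphi=\sum_i\chi_i$ has the required properties. ∎

### 3.2 Short Descriptions

Let $\delta\le1/100$ be a power of two, and let $\Phi=\delta\mathbb Z\cap[0,R+2]$.

**Definition 3.3.** A *$\delta$-reference* for $(K,S,Y)$ is a stored vector $w:S\to\delta\mathbb Z$, nondecreasing in time, such that at every moment $w\le w^*\le w+3\delta$ for some ranking. A *$\tau$-fit* of a vector $f$ on $S$ is a function $\varphi:S\to\Phi$ with
$$[f]\le[w+\varphi]\le[f]+\tau.$$

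Any nondecreasing $\hat w$ with $|\hat w-w^*|\le\delta$ yields the $\delta$-reference $\delta\lfloor\hat w/\delta\rfloor-\delta$. Each entry of a reference changes $O(R/\delta)$ times. Note also that $w+R+2\ge1$.

We store a fit as its list of *steps*, the maximal intervals on which it is constant. It has at most $1+\operatorname{var}\varphi/\delta$ steps.

**Lemma 3.4.** *If a real function $\varphi\ge0$ satisfies $|[w^*+\varphi]-[f]|\le\beta$, then $f$ has a $(2\beta+5\delta)$-fit of variation at most $\operatorname{var}\varphi$.*

*Proof.* Choose $\zeta$ uniformly from $[0,\delta)$, and round $\varphi+\beta+3\delta+\zeta$ up to multiples of $\delta$. The result satisfies both inequalities of a fit. The expected absolute difference of two rounded values equals the original one, so for some $\zeta$ the variation does not grow. Capping at $R+2$ changes no truncated sum and does not increase the variation. ∎

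**Lemma 3.5.** *For a stored vector $f$ and a fixed $\tau$, there is a data structure that handles a change to one entry of $f$ or $w$ in $O(\log n)$ time. If a $\tau$-fit exists, it reports one with the fewest steps, in $O(\log n)$ time per step.*

*Proof.* The permitted values at each rim vertex form an interval of $\Phi$. Store their intersection over each block in a segment tree. Going from left to right, repeatedly take the longest interval of vertices with a common permitted value. ∎

### 3.3 Passing to a Larger Disc

Let $H$ be a child of $P$, and let $h\supseteq h'$ be holes of $H$ and $P$, respectively. We call the discs $D=G-G_h$ and $D'=G-G_{h'}$ *consecutive*. Note that $D\subseteq D'$. Let $S$ and $S'$ be their rims. For $u\in V(D)$ and $y\in S'$, splitting a shortest path at its first vertex in $G_h$ gives
$$d_{D'}(u,y)=\min_{x\in S}\bigl(d_D(u,x)+d_{D'}(x,y)\bigr).\tag{3}$$
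The next lemma describes the effect of perturbing the first summand.

**Lemma 3.6.** *For $\psi:S\to[0,\infty)$ and $y\in S'$, let*
$$\psi'(y)=\min_{x\in S}\bigl(d_D(u,x)+\psi(x)+d_{D'}(x,y)\bigr)-d_{D'}(u,y).$$
*Then $\psi'\ge0$ and $\operatorname{var}\psi'\le\operatorname{var}\psi$.*

Paths from $x$ may re-enter $D$ many times, so we grow the disc one arc at a time. A single arc is handled by the following inequality.

**Lemma 3.7.** *Let $p_0,\dots,p_m$ be reals with $p_0=p_m=0$, and let $b_0\le\dots\le b_t\ge\dots\ge b_m$. Put $p_i'=\min(p_i,b_i)-\min(0,b_i)$. Then*
$$\sum_i|p_i'-p'_{i-1}|\le\sum_i|p_i-p_{i-1}|.$$

*Proof.* The variation of a sequence is the sum of the variations of its positive and negative parts. We have
$$(p')^+=\min(p^+,b^+),\qquad(p')^-=(p^--b^-)^+.$$
So each part $r$ is transformed by a rule $r_i'=F(r_i,b_i)$. In both cases $0\le F(r,b)\le r$, and $F$ is nondecreasing in both arguments and 1-Lipschitz in the first. For $1\le i\le t$,
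$$r'_{i-1}-r'_i\le F(r_{i-1},b_i)-F(r_i,b_i)\le(r_{i-1}-r_i)^+.$$
The variation of a sequence starting at $0$ is its last term plus twice its total decrease. Since $r_t'\le r_t$, the variation on $0,\dots,t$ does not grow. The same argument applies to $m,m-1,\dots,t$. ∎

*Proof of Lemma 3.6.* Nonnegativity follows from (3). Let $Z=S\cup(V(D')\setminus V(D))$. This set contains $S'$ and the ends of all edges of $D'$ outside $D$.

*Ordering the edges.* Obtain $K_0$ from $D$ by attaching each vertex of $V(D')\setminus V(D)$ through a forest in $D'$, each of whose trees has exactly one vertex in $D$. These roots lie in $S$. All remaining edges of $D'$ lie in one face $f_0$ of $K_0$.

Delete these remaining edges from $D'$ one by one, each time choosing an edge on the boundary of the face that contains $h'$. Such an edge exists as long as that face is a proper subset of the connected set $f_0$. Reversing the deletions gives graphs $K_0\subset K_1\subset\dots\subset D'$.

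Let $f_j$ be the face of $K_j$ containing $h'$. Let $\sigma_j$ be the cyclic sequence of occurrences of vertices of $Z$ on its boundary walk. The $j$-th edge splits $f_{j-1}$ in two, and one part is $f_j$. Hence $\sigma_j$ is a subsequence of $\sigma_{j-1}$ in which the ends of this edge are consecutive.

*One relaxation.* We keep a current digraph $K$, the function $a=d_K(u,\cdot)$, and a function $g$ on $Z$. To *relax* an arc $x\to x'$ of weight $\ell$, we set
$$a'(y)=\min\{a(y),\,a(x)+\ell+d_K(x',y)\},\qquad g'(y)=\min\{g(y),\,g(x)+\ell+d_K(x',y)\},$$
and add the arc to $K$. Suppose that $K\subseteq K_j$ and that $x,x'$ are equal or consecutive in $\sigma_j$. We show that the variation of $g-a$ on $\sigma_j$ does not grow.

Let $z=g(x)-a(x)$, $p=g-a-z$, and $b(y)=a(x)+\ell+d_K(x',y)-a(y)$. Then
$$g'-a'-z=\min(p,b)-\min(0,b).$$
Two disjoint connected vertex sets cannot alternate on a facial walk. By Lemma 3.1, every nonempty sublevel set of $b$ on $\sigma_j$ is therefore a cyclic interval containing the occurrences of $x'$.

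At the chosen occurrence of $x$ we have $p=0$, so the right-hand side is $0$ whatever $b$ is. Replace $b$ there by its minimum $b(x')$. The nonempty sublevel sets remain cyclic intervals, and now all contain this occurrence. Cutting the cyclic sequence at it gives the setting of Lemma 3.7, which proves the claim.

*The whole process.* Start with $K=K_0$ and $g(y)=a(y)+\psi(x)$, where $x\in S$ is the root of the tree containing $y$. A vertex of $S$ is its own root. As $h$ is bounded by a simple cycle, the occurrences of each tree are consecutive in $\sigma_0$. So $g-a$ has variation $\operatorname{var}\psi$.

First relax the trivial arc $x\to x$ of weight $0$ for each $x\in S$, leaving $K$ unchanged. Afterwards
$$g(y)=\min_{x\in S}\bigl(d_D(u,x)+\psi(x)+d_K(x,y)\bigr)\qquad\text{for all }y\in Z.$$
Then relax both arcs of each remaining edge, in the order found above. This preserves the displayed identity, because a shortest path uses a new arc at most once. At the end $g-a=\psi'$ on $S'$, and $S'$ is a subsequence of the last $\sigma_j$. ∎

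## 4 The Decremental Approximate Closure

This section proves a weighted, decremental counterpart of [11, Theorem 5.1].

**Theorem 4.1.** *There is $\kappa=O(\log^3n)$ with the following property. Let $K=K_1\cup\dots\cup K_q\subseteq G$. Let $U_i$ be a union of $O(1)$ rims of $K_i$, with $V(K_i)\cap V(K_j)\subseteq U_i\cap U_j$ for $i\ne j$. Put $U=\bigcup_iU_i$ and $k=|U|$.*

*Given $\eta$-estimates $M_i$ of $d_{K_i}$ on $U_i\times U_i$, where $\eta\le1/\kappa$, we can maintain $\kappa\eta$-estimates of $d_K$ on $U\times U$. They are correct with high probability, and the expected total time is $k^2(qL/\eta)^{O(1)}$.*

In this section, $\widetilde O$ hides factors $(qL/\eta)^{O(1)}$. Let $M(x,y)=\min_iM_i(x,y)$, where missing entries are infinite. Let $\delta$ be the power of two in $[\eta R,2\eta R)$, and put $\theta=28\delta$. We take $\kappa$ to be a large constant multiple of $R\log n$, so that $\theta\log n$ is at most a small constant.

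### 4.1 Covering the Incoming Arcs

**Lemma 4.2.** *In $\widetilde O(k^2)$ total time we can maintain a family of subsets of $U$, called* cells, *such that each vertex enters and leaves cells $\widetilde O(1)$ times in total. For any $y\in U$ we can compute in $\widetilde O(1)$ time a* cover *of $y$. This is a list of at most $p=\widetilde O(1)$ pairs $(C,c)$, where $C$ is a cell, such that:*

1. *$M(x,y)\le c$ for all $x\in C$;*
2. *every $x\ne y$ with $M(x,y)<\infty$ belongs to the cell of a pair with $c\le(1+\theta)M(x,y)$.*

*The cells and covers are determined by the current input matrices.*

*Proof.* Fix $i$, one of the rims $S$ forming $U_i$, and a scale $\Delta$. We maintain a $\delta$-reference for the reverse of $K_i$, with $Y=U_i$.

The function $\rho(y)=\operatorname{rk}\{x\in S:M_i(x,y)\le2\Delta\}$ is a ranking and only decreases. Let $\hat c(x)$ be the sum (1) with estimates in place of distances, and let $\mu=\sum_yn^{\rho(y)}\le e^R$. By Jensen's inequality,
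$$c(x)\ge\hat c(x)\ge\mu\,(c(x)/\mu)^{1+\eta}\ge e^{-\eta R}c(x).$$
Thus $-\ln\hat c$ is nondecreasing and within $\delta$ of $w^*$, and it yields a $\delta$-reference $w$. A changed matrix entry affects one term, and a changed rank affects $|S|$ terms. The total cost is $\widetilde O(k^2)$.

The cells are the sets $\{x\in I:w(x)=\omega\}$, for all blocks $I$ and all possible values $\omega$.

For each $y\in U_i$, keep the structure of Lemma 3.5 for $f=M_i(\cdot,y)/\Delta$ and $\tau=7\delta$. By Lemmas 3.2 and 3.4, it returns a fit with $O(R/\delta)$ steps. Split the steps into blocks. For each block $I$ with value $z$, and each $\omega$ with $\omega+z<1$, output the cell of $(I,\omega)$ with $c=\Delta(\omega+z)$. The cover is the union of these lists over all $i$, $S$ and $\Delta$.

Property 1 follows from the definition of a fit. For property 2, take $i$ attaining $M(x,y)$, and the scale with $M(x,y)/\Delta\in(1/4,1/2]$. Then $x$ is covered with $c\le M(x,y)+7\delta\Delta\le(1+\theta)M(x,y)$. ∎

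### 4.2 An Even–Shiloach Tree with Random Witnesses

We will run many single-source computations over the same cells. They cannot each afford to read every change to $M$. Let $J=\lceil\log_2n\rceil$ and $\alpha=(1+\theta)^{J+1}$.

**Lemma 4.3.** *Let $\gamma>0$, let $\Lambda$ be a positive integer, and let $\sigma:U\to[0,\infty]$ be nondecreasing offsets, each changing $\widetilde O(1)$ times. In $\widetilde O(k\Lambda)$ additional expected time we can maintain nondecreasing labels $\lambda(y)\in\{0,\dots,\Lambda,\infty\}$ such that:*

1. *$\gamma\lambda(y)\ge\min_z(\sigma(z)+d_K(z,y))$;*
2. *$\lambda(y)\le\lceil\sigma(y)/\gamma\rceil$, and $\lambda(y)\le\lambda(x)+\lceil\alpha M(x,y)/\gamma\rceil$ for $x\ne y$, whenever the respective right-hand side is at most $\Lambda$.*

*Proof.* Define
$$N_j(y,r)=\{x\ne y:\gamma\lambda(x)+(1+\theta)^jM(x,y)\le\gamma r\}.$$
These sets shrink with $j$ and with time, and their members have labels below $r$.

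All labels start at $0$. A vertex $y$ with finite label $r$ is *settled* if $\sigma(y)\le\gamma r$ or it holds a *witness* in $N_0(y,r)$. While unsettled vertices exist, take one, $y$, with the least label $r$. For every pair $(C,c)$ in its cover and every $j\in\{0,\dots,J\}$, consider the *candidate set*
$$\{x\in C:\lambda(x)<r,\ \gamma\lambda(x)+(1+\theta)^jc\le\gamma r\}.$$
By Lemma 4.2, the union of the candidate sets of index $j$ contains $N_{j+1}(y,r)$ and is contained in $N_j(y,r)$.

If all candidate sets of index $J$ are empty, increase $\lambda(y)$ by one, where $\Lambda+1$ means $\infty$. Otherwise, choose uniformly one of the nonempty candidate sets, of any index. A uniformly random member of it becomes the witness of $y$.

*Correctness.* Property 1 follows by induction on the label. When $\lambda(y)$ is raised from $r$, we have $\sigma(y)>\gamma r$ and $N_{J+1}(y,r)=\emptyset$. Both facts persist, which gives property 2.

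*Implementation.* Keep each cell in a search tree ordered by label, with subtree sizes. Candidate sets are then prefixes. If $x$ is the witness of $y$, register $y$ at the entry $M(x,y)$, which changes $\widetilde O(1)$ times. Also keep $y$ in a heap at $x$, keyed by the largest label at which $x$ remains a valid witness. Each label increment, each drawn witness, and each change of an offset or a cell now costs $\widetilde O(1)$. No other work is done.

*The number of draws.* It remains to show that each pair $(y,r)$ draws $\widetilde O(1)$ witnesses in expectation. Give each pair its own stream of random bits, and break all ties by vertex number.

Handling a vertex depends only on the inputs, its own stream, and the smaller labels. Once all vertices with labels below $r$ are settled, they stay settled until the next update. Hence the values $\min(\lambda(x),r)$ at the end of each update are determined by the inputs and the streams of the pairs $(\cdot,r')$ with $r'<r$. They already have these values whenever a vertex of label $r$ is handled. Condition on those inputs and streams. This fixes the entire evolution of the sets $N_j=N_j(y,r)$ and of the candidate sets.

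At a draw, $N_J\ne\emptyset$. Since $|N_0|\le2^J$, some $j<J$ has $|N_j|\le2|N_{j+1}|$. So some candidate set $A\subseteq N_j$ has size at least $|N_j|/(2p)$. Order $A$ by the time at which its members leave $N_0$. Call the draw *lucky* if it selects $A$ and then one of its last $\lceil|A|/2\rceil$ members. Whatever the earlier draws were, this has probability at least $1/(2p(J+1))$.

If another draw follows a lucky one, at least half of $A$ has left $N_0$, and hence $N_j$, in between. So $\sum_{j<J}\ln|N_j|$ has dropped by at least $1/(4p)$. This sum never increases, and lies in $[0,J\ln n]$ at every draw. There are thus $O(pJ\log n)$ lucky draws, and $O(p^2J^2\log n)$ draws in expectation. ∎

### 4.3 Proof of Theorem 4.1

For a hop bound $b$, run Lemma 4.3 for every scale $\Delta$, with $\gamma=\theta\Delta/(b+1)$ and $\Lambda=\lceil2(b+1)/\theta\rceil$. Output the least value of $\gamma\lambda(y)$ over the scales, rounded up to a power of $1+\theta$. This *$b$-hop search* takes $\widetilde O(kb)$ expected time.

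Consider distinct vertices $x_0,\dots,x_m=y$ with $m\le b$, and let
$$\nu=\sigma(x_0)+\alpha\sum_iM(x_{i-1},x_i).$$
If $1\le\nu\le2nW$, take the scale with $\Delta/2<\nu\le\Delta$. Property 2 gives $\gamma\lambda(y)\le\nu+(b+1)\gamma\le(1+2\theta)\nu$. So the output is at most $(1+\theta)^3\nu$.

We now apply Bernstein's hierarchy [3]. Let $j^*=\lceil\log_2k\rceil$. For $0\le j\le j^*$, put each vertex of $U$ into $Q_j$ independently with probability $2^{-j}$, and let $Q_{j^*+1}=\emptyset$. Let $b_j=c_0\,2^j\lceil\log_2n\rceil$ for a large integer constant $c_0$.

For every $s\in Q_j$, run a $b_j$-hop search from $s$, and another in the reversed graph. In the forward search, $\sigma(s)=0$. For $z\in Q_{j+1}\setminus\{s\}$, the offset $\sigma(z)$ is the estimate of $d_K(s,z)$ from the level-$(j+1)$ reverse search of $z$. All other offsets are infinite. Reverse searches are symmetric. By property 1, no search underestimates a distance.

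Let $\beta_j=\alpha(1+\eta)(1+\theta)^{3(j^*+1-j)}$. Then $\beta_0=1+O(\eta R\log n)\le1+\kappa\eta/3$. We show by downward induction that the level-$j$ outputs are at most $\beta_j$ times the distance.

Fix a moment, vertices $s\ne y$ of $U$, and a shortest $s\to y$ path in $K$, chosen independently of the samples. Let $s=x_0,\dots,x_m=y$ be its vertices in $U$. Each segment between consecutive ones lies in a single $K_i$ and has both ends in $U_i$. So $M$ overestimates its length by a factor of at most $1+\eta$.

If $m\le b_j$, use the whole sequence. Otherwise $j<j^*$, and with high probability one of the last $b_j$ vertices belongs to $Q_{j+1}$; use the suffix starting there. In both cases $\nu\le\beta_{j+1}d_K(s,y)$, which completes the induction. A union bound covers all pairs, levels and moments.

Since $Q_0=U$, one more rounding gives the required estimates. The expected time is $\sum_j(k/2^j)\cdot\widetilde O(kb_j)=\widetilde O(k^2)$. ∎

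## 5 The Decremental Distance Oracle

From now on, $\delta=\Theta(\varepsilon/\log n)$ is a power of two and $\eta=\Theta(\delta/\log^3n)$, both with sufficiently small constants. The notation $\widetilde O$ now hides factors $(L/\varepsilon)^{O(1)}$.

Put $U(H)=V(H)$ for a leaf $H$, and $U(H)=\partial H_1\cup\partial H_2$ for a piece with children $H_1,H_2$. Then $\partial H\subseteq U(H)$ and $\sum_H|U(H)|^2=O(n\log n)$.

### 5.1 Distance Matrices

**Lemma 5.1.** *For every piece $H$, and every $K$ that is $H$, $G$, or a disc of $H$, we can maintain $\eta$-estimates of $d_K$ on $U(H)\times U(H)$. They are correct with high probability, and the expected total time is $\widetilde O(n)\cdot2^{O(\sqrt{\log n\log\log n})}$.*

*Proof.* As in [11], we first maintain internal and external matrices. Let $\mathrm{In}(H)$ and $\mathrm{Ex}(H)$ estimate $d_H$ and $d_{G-H}$ on $\partial H\times\partial H$.

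Theorem 4.1 multiplies the error by $\kappa$, so we merge many levels at once. Let $\ell=\lceil\sqrt{\log n\log\log n}\rceil$. Mark the leaves, and the pieces whose depth is divisible by $\ell$. Distances inside a leaf are recomputed directly. All other matrices come from Theorem 4.1, applied to the following parts.

1. For $\mathrm{In}(H)$, the parts are the at most $2^\ell$ topmost marked proper descendants of $H$, with their internal matrices.
2. For $\mathrm{Ex}(H)$, let $A$ be the lowest marked proper ancestor of $H$. One part is $G-A$ with $\mathrm{Ex}(A)$, omitted if $A$ is the root. The others are the siblings of $H$ and of its ancestors below $A$, with their internal matrices.
3. For the matrices in the statement, the parts are the children of $H$, together with those graphs $G_h$ that are contained in $K$. The matrix of $G_h$ is a submatrix of $\mathrm{Ex}(H)$. If $H$ is a leaf, it replaces its children, and each of its vertices is treated as a rim.

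In each case the parts are edge-disjoint and meet only in their terminal sets $U_i$. Their union is the desired graph, and their terminals include the desired vertices.

The dependencies are acyclic and have depth $O(1+\log n/\ell)$. Changes are propagated in that order. An application at depth $i$ uses input accuracy $(3\kappa)^i\eta_0$, where the factor $3$ allows us to round earlier outputs again. It suffices to take $\eta_0=\eta/\kappa^{O(1+\log n/\ell)}$.

Each application has $q=2^{O(\ell)}$ parts and $k^2\le q\sum_i|U_i|^2$. Each matrix is an input to $2^{O(\ell)}$ applications. The total time is therefore $n\,2^{O(\ell)}(L/\eta_0)^{O(1)}$, which is the stated bound. ∎

### 5.2 References for All Vertices of a Piece

A query may start at any vertex, so we need references with $Y=V(H)$. The sum (1) is then too long to maintain term by term. We estimate it instead.

Let $s(H)=\sum|U(H')|^2$, summed over the subtree of $H$. Then $\sum_Hs(H)=O(n\log^2n)$.

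**Lemma 5.2.** *Let $D$ be a disc of $H$. Let $\sigma$ be nondecreasing offsets on $V(H)$, with values in $\{0,\infty\}\cup[1,(nW)^{O(1)}]$, each changing $\widetilde O(1)$ times. In $\widetilde O(s(H))$ additional time we can maintain $O(\eta\log n)$-estimates of $\min_u(\sigma(u)+d_D(u,v))$ for all $v\in V(H)$.*

*Proof.* Form a graph on $V(H)$ whose arcs are the entries of the matrix of $d_D$ on $U(H)$, and of the matrices of $d_{H'}$ on $U(H')$ for all proper descendants $H'$. As in [4], every shortest path of $D$ between vertices of $H$ splits into $O(\log n)$ subpaths represented by these arcs.

To see this, descend the decomposition as long as the path avoids $U(H')$; such a path lies in one child. At the first piece $H'$ where it meets $U(H')$, one arc spans its first and last vertices in $U(H')$. The prefix, if nontrivial, lies in a child $H''$ and ends in $\partial H''\subseteq U(H'')$. One more arc spans the part of this prefix from its first vertex in $U(H'')$, and we continue downwards. The suffix is symmetric.

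Maintain $O(\log n)$ layers of the Bellman–Ford recurrence on this graph. Keep each minimum in a heap and round it up to a power of $1+\eta$. Every value and every arc weight changes $\widetilde O(1)$ times, which gives the time bound. ∎

**Lemma 5.3.** *In $\widetilde O(n)$ additional time we can maintain, with high probability, a $\delta$-reference for $(D,S,V(H))$ at every scale, for every piece $H$ and every disc $D$ of $H$ with rim $S$.*

*Proof.* Fix $D$ and work at one scale. For each bit position $i\ge0$, split $S$ into two sets according to bit $i$ of the index. Lemma 5.2 in the reversed graph estimates, within a factor $2$, the distance from each $u\in V(H)$ to each of the two sets.

Let $\rho(u)$ be one plus the largest $i$ for which both estimates are at most $2$, or $0$ if there is no such $i$. The rank of a set with at least two members is one plus the highest bit in which two of them differ. Hence $\rho$ is a ranking, and it only decreases.

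Following [5], draw independent exponential variables $\xi_u$ of rate $1$, and let
$$m(x)=\min_{u\in V(H)}\bigl(\ln\xi_u-\rho(u)\ln n+d_D(u,x)\bigr).$$
The ranks and distances are independent of the $\xi_u$. So at any fixed moment, $e^{m(x)}$ is exponential with rate $c(x)$. Thus $m(x)-w^*(x)$ is distributed as the logarithm of a rate-one exponential variable. That distribution has median $\ln\ln2$, and its density is bounded below near the median.

Take the median of $O(\delta^{-2}\log n)$ independent copies of $m(x)$ and subtract $\ln\ln2$. By Hoeffding's inequality, with high probability the result is within $\delta/2$ of $w^*(x)$, for all $x$ and at all moments.

With high probability, all $|\ln\xi_u|$ are $O(\log n)$. Adding a common $O(R)$ then puts the offsets $\ln\xi_u-\rho(u)\ln n$ in $[1,O(R)]$. They are nondecreasing and change $O(\log n)$ times each. The shifted minimum at $x\in S$ is $O(R)$, as the term $u=x$ shows. Lemma 5.2 therefore maintains each copy with additive error $O(\eta R\log n)\le\delta/2$. The resulting median is nondecreasing and yields a $\delta$-reference. ∎

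### 5.3 Answering Queries

We keep the following data at every scale, for both $G$ and its reverse.

Let $D\subseteq D'$ be consecutive discs of $H$ and its parent $P$. Let $S,S'$ be their rims and $w,w'$ their references. Let $M$ estimate $d_{D'}$ on $U(P)\supseteq S\cup S'$. For $\varphi:S\to\Phi$ and $y\in S'$, put
$$f_\varphi(y)=\Bigl[\min_{x\in S}\bigl(w(x)+\varphi(x)+M(x,y)\bigr)\Bigr].$$
For a block $I$ and $z\in\Phi$, let $\varphi_{I,z}$ equal $z$ on $I$ and $R+2$ elsewhere.

We maintain every vector $f_{\varphi_{I,z}}$, using one heap of the values $w(x)+M(x,y)$, $x\in I$, for each pair $(I,y)$. Each vector is stored in the structure of Lemma 3.5, with reference $w'$ and tolerance $11\delta$. We also keep a range-minimum tree for $w'$. Each $x$ lies in $O(\log n)$ blocks, and entries of $w$, $w'$ and $M$ change $\widetilde O(1)$ times. The cost is thus $\widetilde O(|S||S'|)$ per pair of discs, and $\widetilde O(n)$ in total.

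In the next two lemmas, $u\in V(H)$. We write $a=d_D(u,\cdot)$ on $S$, and $a'=d_{D'}(u,\cdot)$ on $S'$.

**Lemma 5.4.** *If $\varphi:S\to\Phi$ satisfies $[w+\varphi]\ge[a]$, then $f_\varphi$ has an $11\delta$-fit of variation at most $\operatorname{var}\varphi+2T$.*

*Proof.* Let $w^*$ and $w'^*$ be the exact vectors behind the two references. Lemma 3.2 gives functions $\varphi^*$ and $\varphi'^*$, of variation at most $T$, with $[w^*+\varphi^*]=[a]$ and $[w'^*+\varphi'^*]=[a']$.

Set $\psi=(\varphi-\varphi^*)^+$. Then $[w^*+\varphi]=[a+\psi]$. Indeed, where $a\ge1$, both sides equal $1$. Where $a<1$, we have $w^*+\varphi\ge w+\varphi\ge a=w^*+\varphi^*$, so $\psi=\varphi-\varphi^*$.

Lemma 3.6 gives $\psi'\ge0$ with $\operatorname{var}\psi'\le\operatorname{var}\varphi+T$ and
$$\Bigl[\min_{x\in S}\bigl(w^*(x)+\varphi(x)+d_{D'}(x,\cdot)\bigr)\Bigr]=[a'+\psi']=[w'^*+\varphi'^*+\psi'].$$
The left-hand side is within $3\delta$ of $f_\varphi$. Replacing $w^*$ by $w$ lowers it by at most $3\delta$. Replacing $d_{D'}$ by $M$ raises it by at most $\eta\le\delta$, since $w+\varphi\ge0$ and so only distances below $1$ matter. Now apply Lemma 3.4 to $\varphi'^*+\psi'$. ∎

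**Lemma 5.5.** *Given a $\tau$-fit $\varphi$ of $a$, we can compute a $(\tau+34\delta)$-fit of $a'$ of variation at most $\operatorname{var}\varphi+2T$. The time is polynomial in $\operatorname{var}\varphi$, $\log n$ and $1/\delta$.*

*Proof.* By (3),
$$[a']\le f_\varphi\le[a']+\tau+\delta.\tag{4}$$

Split the steps of $\varphi$ into blocks $I$ with values $z$. Then $f_\varphi$ is the pointwise minimum of the vectors $f_{\varphi_{I,z}}$. Each $\varphi_{I,z}$ is at least $\varphi$ and has variation $O(R)$. By Lemma 5.4, its stored structure returns an $11\delta$-fit with $O(R/\delta)$ steps. The pointwise minimum $\chi$ of these fits is an $11\delta$-fit of $f_\varphi$, and we compute it by merging the lists of steps.

The variation of $\chi$ may be too large, so we reduce it. Let $g=[w'+\chi]$. Take the fit of $f_\varphi$ promised by Lemma 5.4, add $11\delta$, and cap it at $R+2$. This shows that $g$ has a $22\delta$-fit of variation at most $\operatorname{var}\varphi+2T$. It remains to compute a $22\delta$-fit of $g$ with least variation.

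In each step of $\chi$, choose a representative vertex minimizing $w'$. Suppose that $\chi=z$ on this step. A value $z'$ is permitted at $y$ exactly when
$$0\le[w'(y)+z']-[w'(y)+z]\le22\delta.$$
As $w'(y)$ grows, the middle expression moves monotonically towards $0$. So a value permitted at the representative is permitted throughout the step.

It therefore suffices to choose permitted values at the representatives so as to minimize the variation, and to extend them over the steps. Dynamic programming does this in $O(|\Phi|^3)$ time per representative. The result is a $33\delta$-fit of $f_\varphi$, and (4) completes the proof. ∎

**Theorem 5.6.** *Consider a planar digraph with $n$ vertices, $O(n)$ arcs and integer weights in $[1,W]$, and let $\varepsilon\in(0,1)$. There is a data structure that processes any obliviously chosen sequence of arc deletions and weight increases in expected total time*
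$$n\cdot2^{O(\sqrt{\log n\log\log n})}\cdot(\log(nW)/\varepsilon)^{O(1)},$$
*including initialization, plus $O(1)$ per update. It answers a distance query in $(\log(nW)/\varepsilon)^{O(1)}$ worst-case time. With high probability, for all pairs $u,v$ and at all moments, the answer lies between $d(u,v)$ and $(1+\varepsilon)d(u,v)$.*

*Proof.* We work in the graph $G$ of Section 2 and maintain everything described above, together with one more table.

Let $H_1,H_2$ be siblings. Since $H_2$ is connected, it lies in $G_h$ for a single hole $h$ of $H_1$. The disc $D_1=G-G_h$ is connected and edge-disjoint from $H_2$. So it lies in $G_{h'}$ for a single hole $h'$ of $H_2$. Let $D_2=G-G_{h'}$, and let $S_1,S_2$ be the two rims. For $u\in V(H_1)$ and $v\in V(H_2)$,
$$d_G(u,v)=\min_{x\in S_1,\ y\in S_2}\bigl(d_{D_1}(u,x)+d_G(x,y)+d_{D_2}(y,v)\bigr).\tag{5}$$
To see this, let $x$ be the first vertex of a shortest path that lies in $G_h$, and let $y$ be its last vertex in $G_{h'}$. As $x\in V(D_1)\subseteq V(G_{h'})$, the vertex $y$ does not precede $x$.

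At each scale, let $w_1$ be the reference of $D_1$, and let $w_2$ be the reference of the reverse of $D_2$. Let $M$ estimate $d_G$ on $\partial H_1\cup\partial H_2$. For all blocks $I_1\subseteq S_1$ and $I_2\subseteq S_2$, keep in a heap
$$\min_{x\in I_1,\ y\in I_2}\bigl(w_1(x)+M(x,y)+w_2(y)\bigr).$$
Over all ordered pairs of siblings, this costs $\widetilde O(n)$. The total update time is therefore dominated by Lemma 5.1.

To answer a query $(u,v)$ with $u\ne v$, choose leaves containing $u$ and $v$. If they coincide, Lemma 5.1 provides the answer. Otherwise, let $H_1,H_2$ be the children of their lowest common ancestor that contain the respective leaves.

For each piece on the tree path from the leaf of $u$ to $H_1$, select the hole containing the leaf of $v$. This gives a chain of consecutive discs ending in $D_1$. Fix a scale. The first rim has $O(1)$ vertices, so Lemma 5.1 directly yields a $2\delta$-fit of the distances from $u$, of variation $O(R)$.

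Apply Lemma 5.5 along the chain. Both the error and the variation grow only additively. We obtain a $\tau$-fit $\varphi_1$ of $d_{D_1}(u,\cdot)$ with $\tau=O(\delta\log n)$, and every intermediate fit has variation $O(R\log n)$. Symmetrically, we obtain a $\tau$-fit $\varphi_2$ of $d_{D_2}(\cdot,v)$. After splitting their steps into blocks, the table gives
$$\nu=\min_{x,y}\bigl(w_1(x)+\varphi_1(x)+M(x,y)+w_2(y)+\varphi_2(y)\bigr).$$
Return the least value of $\Delta\nu$ over the scales $\Delta$ at which $\nu<1$.

Both $w_1+\varphi_1$ and $w_2+\varphi_2$ are nonnegative. If $\nu<1$, they are thus both below $1$ at a minimizing pair, and bound the corresponding distances from above. So the answer is never too small.

Now consider the scale at which the scaled distance $d$ from $u$ to $v$ lies in $(1/4,1/2]$. By (5) and the choice of $\delta$,
$$\nu\le d+2\tau+\delta\le(1+\varepsilon)d<1.$$
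So the answer is at most $1+\varepsilon$ times the distance. There are $O(L)$ scales, and each takes $(\log n/\varepsilon)^{O(1)}$ time. ∎

## 6 Extensions of the Distance Oracle

The data structure of [11] records, for each arc, whether it still lies on a cycle. Our matrices give a weighted version of this information.

**Corollary 6.1.** *Within the update time of Theorem 5.6, and with high probability, one can explicitly maintain $(1+\varepsilon)$-approximations to the length of a shortest directed cycle through each arc, and to the weighted girth.*

*Proof.* Loops are trivial. For any other input arc $uv$, both ends of its copy lie in one leaf $H$. The matrix of $d_G$ on $U(H)$ thus approximates the input distance from $v$ to $u$, and this entry changes $\widetilde O(1)$ times. Add the rounded weight of $uv$, and keep all these sums in a heap. Rescaling $\varepsilon$ gives the claim. ∎

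Two questions remain open here. The subpolynomial factor arises only because Theorem 4.1 multiplies the error by $\kappa$, and we do not know whether polylogarithmic amortized update time is possible. We also do not know how to handle updates chosen in response to earlier answers.
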